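\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\calE}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\newcommand{\cx}{\leq_{\mathrm{cx}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\numberwithin{equation}{section}

\title{Optimal concentration of cover times without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

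\begin{document}

\begin{abstract}
We show that the cover time of any finite irreducible Markov chain is dominated in the convex order by a marginal of a squared Bessel process. The parameters are the mean cover time and the maximal hitting time. Consequently, the square root of the cover time satisfies a Gaussian concentration inequality. Up to unspecified constants, this concentration was known for reversible chains, through the isomorphism with the Gaussian free field. Our comparison is optimal, already for simple random walks on graphs. It also holds for the entrance time of the occupation field into an arbitrary increasing set.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{cover time} $\taucov$ of a finite Markov chain is the first time at which every state has been visited. Let $\tcov$ be its expectation from the worst starting point, and let $\thit$ be the largest expected hitting time. Aldous \cite{Aldous91} proved that $\taucov$ satisfies a law of large numbers as soon as $\thit=o(\tcov)$. For reversible chains much more is known, thanks to the generalized second Ray--Knight theorem \cite{EKMRS00}, which relates occupation times to the Gaussian free field (GFF). Ding, Lee and Peres \cite{DLP12} used it to determine the order of $\tcov$, and raised the question of the concentration of $\taucov$. The GFF predicts exponential tails at the scale $\sqrt{\thit\tcov}$. This was established by Ding \cite{Ding14} for trees and by Zhai \cite{Zhai18} for general graphs.

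These works leave two problems. The first is whether the same concentration holds in the full setting of Aldous' theorem, that is to say for non-reversible chains, for which there is no such isomorphism with a Gaussian field. The second is to find the best possible inequality, which to our knowledge was unknown even for simple random walks. We solve both. For every finite irreducible chain, every starting point $x$ and every $\lambda\geq 0$,
\begin{equation}
\label{Eq intro}
\PP_{x}\Big(\big\vert\sqrt{\taucov}-\sqrt{\E_{x}[\taucov]}\big\vert
\geq\sqrt{\lambda\,\thit}\Big)\leq 2e^{-\lambda},
\qquad
\Var_{x}(\taucov)\leq\thit(2\tcov-\thit).
\end{equation}
The constant in the exponent is optimal, and the variance bound is optimal for each value of the ratio $\tcov/\thit$.

Both bounds come from an exact extremal statement. Let $(Y(s))_{s\geq 0}$ be a squared Bessel process of dimension $2$ started from $\tcov-\thit$. If $x$ is a worst starting point, then
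\begin{equation}
\label{Eq intro cx}
\E_{x}[\psi(\taucov)]\leq\E\big[\psi\big(Y(\thit/2)\big)\big]
\end{equation}
for every convex function $\psi$. For an arbitrary starting point, the same holds with the process of dimension $0$ started from $\E_{x}[\taucov]$. Each of these comparison laws is a limit of rescaled cover times of simple graphs.

The proof uses only that additional occupation time never delays the covering. It therefore applies to any increasing event of the occupation field. In particular, the threshold inequality satisfied by the increasing events of a GFF holds, with the same constant, for the occupation field of any chain at its inverse local times. Unlike the results of \cite{Ding14,Zhai18}, ours concern only the fluctuations, and do not identify the value of $\tcov$.

We work with the martingale given by the conditional expectation of the cover time. Aldous \cite{Aldous16} used this martingale to bound variances when the expected remaining time can only decrease. For a cover time it can also increase, but it stays in a band of width $\thit$ which moves downward. We exploit this through an explicit auxiliary function, in the manner of Burkholder's method for sharp martingale inequalities \cite{Burkholder84}.

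The paper is arranged as follows. Section \ref{Sec Gauss} fixes the notation and recalls what is known in the reversible case. Section \ref{Sec Bessel} introduces the comparison laws and proves a general inequality for increasing processes. In Section \ref{Sec chains} we apply it to Markov chains. Section \ref{Sec sharp} contains the proof of optimality and two questions.

\section{Cover times and the Gaussian free field}
\label{Sec Gauss}

Let $(X_{t})_{t\geq 0}$ be an irreducible continuous-time Markov chain on a finite set $V$, with $\vert V\vert\geq 2$. Its jump rates are $q(x,y)$ for $x\neq y$, and $q(x):=\sum_{y\neq x}q(x,y)$. The \textit{occupation field} $\ell_{t}=(\ell_{t}^{x})_{x\in V}$ is given by
\begin{displaymath}
\ell_{t}^{x}:=\int_{0}^{t}\1_{X_{s}=x}\,ds .
\end{displaymath}
We set $T_{y}:=\inf\{t\geq 0: X_{t}=y\}$ and
\begin{displaymath}
\taucov:=\max_{y\in V}T_{y},
\qquad
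\thit:=\max_{x,y\in V}\E_{x}[T_{y}],
\qquad
\tcov:=\max_{x\in V}\E_{x}[\taucov].
\end{displaymath}
Note that $\thit\leq\tcov$. These four notations will also be used for discrete-time chains. Given a root $o\in V$, we put
\begin{equation}
\label{Eq root}
\sigma(t):=\inf\{s\geq 0:\ell^{o}_{s}>t\},
\qquad
R:=\max_{y\in V}\E_{o}\big[\ell^{o}_{T_{y}}\big].
\end{equation}
A subset $\U$ of $\R^{V}$, or of $[0,+\infty)^{V}$, is \textit{increasing} if $l\in\U$ and $l'\geq l$ coordinatewise imply $l'\in\U$.

The rest of this section serves for comparison and is not used in the proofs. Suppose that the rates are symmetric, so that they are the conductances of an electrical network. Let $\phi$ be the GFF of this network, pinned at $o$. Then $R$ is the largest effective resistance from $o$, and also the largest variance of $\phi$.

\begin{thm}[Eisenbaum--Kaspi--Marcus--Rosen--Shi \cite{EKMRS00}]
Assume that the rates are symmetric. Let $X$ start from $o$ and be independent of $\phi$. For every $t>0$, the fields $\ell_{\sigma(t)}+\frac{1}{2}\phi^{2}$ and $\frac{1}{2}(\phi+\sqrt{2t})^{2}$ have the same law.
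\end{thm}

\begin{thm}[Zhai \cite{Zhai18}]
There are universal constants $c,C>0$ with the following property. Consider the simple random walk on a finite connected graph $(V,E)$. Let $M=\E[\max_{x}\phi(x)]$, and let $R_{\max}$ be the largest effective resistance between two vertices. Then for $\lambda\geq C$,
\begin{displaymath}
\PP\Big(\big\vert\taucov-\vert E\vert M^{2}\big\vert
\geq\vert E\vert\big(\sqrt{\lambda R_{\max}}\,M+\lambda R_{\max}\big)\Big)
\leq Ce^{-c\lambda}.
\end{displaymath}
\end{thm}

We also recall what Gaussian concentration says about increasing events. Let $\U\subseteq\R^{V}$ be an increasing Borel set and let $p(t)=\PP(\phi+\sqrt{2t}\in\U)$. For $s<t$, the sets $\{\phi+\sqrt{2s}\in\U\}$ and $\{\phi+\sqrt{2t}\notin\U\}$ are at Cameron--Martin distance at least $(\sqrt{2t}-\sqrt{2s})/\sqrt{R}$. Talagrand's transportation inequality \cite{Talagrand96} and Marton's argument \cite{Marton96} then give
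\begin{equation}
\label{Eq threshold}
\sqrt{t}-\sqrt{s}\leq
\sqrt{R\log\frac{1}{p(s)}}+\sqrt{R\log\frac{1}{1-p(t)}} .
\end{equation}
We will meet exactly this inequality in Corollary \ref{Cor threshold}.

\section{Squared Bessel laws and increasing processes}
\label{Sec Bessel}

\subsection{The comparison laws}

For background on squared Bessel processes, see \cite[Section~XI.1]{RevuzYor99}. Fix $H>0$. Let $\calE,\calE',\calE_{1},\calE_{2},\dots$ be independent exponential variables of mean $1$. For $a\geq 0$, let $N_{a}$ be an independent Poisson variable of mean $a/H$, and set
\begin{displaymath}
Z_{a}:=H\sum_{i=1}^{N_{a}}\calE_{i},
\qquad
Y_{a}:=Z_{a}+H\calE .
\end{displaymath}
For $\theta<1/H$,
\begin{equation}
\label{Eq Laplace}
\E\big[e^{\theta Z_{a}}\big]=\exp\Big(\dfrac{a\theta}{1-\theta H}\Big),
\qquad
\E\big[e^{\theta Y_{a}}\big]=\dfrac{1}{1-\theta H}\exp\Big(\dfrac{a\theta}{1-\theta H}\Big).
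\end{equation}
So $Z_{a}$ and $Y_{a}$ are the marginals at time $H/2$ of the squared Bessel processes of dimension $0$ and $2$ started from $a$. For $a\leq h\leq a+H$, we introduce the mixture
\begin{displaymath}
\nu_{a,h}:=\Big(1-\dfrac{h-a}{H}\Big)\operatorname{Law}(Z_{a})
+\dfrac{h-a}{H}\operatorname{Law}(Y_{a}).
\end{displaymath}
Its mean is $h$, and its variance is
\begin{equation}
\label{Eq var nu}
2aH+(h-a)\big(2H-(h-a)\big)\leq 2aH+H^{2}.
\end{equation}

Given integrable random variables $\xi$ and $\xi'$, or their laws, we write $\xi\cx\xi'$ if $\E[\psi(\xi)]\leq\E[\psi(\xi')]$ for every convex $\psi:\R\to\R$. When the means are equal, it is enough to check this for the functions $y\mapsto(y-s)_{+}$, $s\in\R$; see \cite[Section~3.A.1]{SS07}. Call $\psi$ a \textit{test function} if it is convex, non-negative and $\mathcal{C}^{2}$, with $\psi'$ and $\psi''$ bounded. Each function $y\mapsto(y-s)_{+}$ is a uniform limit of test functions, so these also suffice.

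Given a test function $\psi$, we define for $c,h\in\R$ and $a\geq 0$
\begin{gather*}
v(c,a):=\E[\psi(c+Z_{a})],
\qquad
g(c,a):=\E[\psi'(c+Y_{a})],
\\
B(c,a,h):=v(c,a)+(h-a)g(c,a).
\end{gather*}
In the sequel $c$ will be the elapsed time, $h$ the expected remaining time, and $[a,a+H]$ a band containing $h$.

\begin{lemma}
\label{Lem B}
The functions $v$ and $g$ are $\mathcal{C}^{1}$, and $B$ has the following properties.
\begin{enumerate}
\item For $a\leq h\leq a+H$, one has $B(c,a,h)=\int\psi(c+y)\,\nu_{a,h}(dy)\geq 0$. In particular, $B(c,0,0)=\psi(c)$.
\item For $h\geq a$, one has $\partial_{a}B(c,a,h)\geq 0$.
\item For $h\leq a+H$, one has $\partial_{c}B(c,a,h)\leq g(c,a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be $\mathcal{C}^{1}$ with bounded derivative. An integration by parts gives $\E[f(y+H\calE)]-f(y)=H\E[f'(y+H\calE)]$, hence
\begin{equation}
\label{Eq ibp}
\E[f(Y_{a})]-\E[f(Z_{a})]=H\,\E[f'(Y_{a})].
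\end{equation}
By differentiating the Poisson weights, we get
\begin{equation}
\label{Eq da}
\dfrac{d}{da}\E[f(Z_{a})]
=\dfrac{1}{H}\big(\E[f(Y_{a})]-\E[f(Z_{a})]\big)=\E[f'(Y_{a})].
\end{equation}
Thus
\begin{displaymath}
\partial_{a}v=g,
\qquad
\partial_{a}g=\E[\psi''(c+Y_{a}+H\calE')]\geq 0,
\qquad
\partial_{c}g=\E[\psi''(c+Y_{a})]\geq 0 .
\end{displaymath}
Moreover, \eqref{Eq ibp} with $f=\psi'(c+\cdot)$ reads $\partial_{c}v=g-H\partial_{c}g$. All these derivatives are continuous. Point (1) follows from \eqref{Eq ibp} with $f=\psi(c+\cdot)$. Points (2) and (3) follow from
\begin{displaymath}
\partial_{a}B=(h-a)\,\partial_{a}g,
\qquad
\partial_{c}B-g=(h-a-H)\,\partial_{c}g .
\qedhere
\end{displaymath}
\end{proof}

By (1) and (2),
\begin{equation}
\label{Eq monotone a}
\nu_{a,h}\cx\nu_{a',h}
\qquad\text{whenever } 0\leq a\leq a'\leq h\leq a+H .
\end{equation}

\subsection{Potentials confined to a decreasing band}

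Let $(\F_{t})_{t\geq 0}$ be a filtration satisfying the usual conditions. Let $(C_{t})_{t\geq 0}$ be a continuous, adapted, non-decreasing process, with $C_{0}=0$ and $\E[C_{\infty}]<+\infty$. Its \textit{potential} is the c\`adl\`ag version of
\begin{displaymath}
h_{t}:=\E[C_{\infty}-C_{t}\mid\F_{t}].
\end{displaymath}
We assume that $h_{0}$ is deterministic.

\begin{prop}
\label{Prop band}
Let $(a_{t})_{t\geq 0}$ be a c\`adl\`ag, adapted, non-increasing and non-negative process. Let $a_{0-}$ be a constant with $a_{0-}\geq a_{0}$. Assume that a.s.,
\begin{equation}
\label{Eq band}
a_{t-}\leq h_{t}\leq a_{t}+H
\qquad\text{for all } t\geq 0 .
\end{equation}
Then $C_{\infty}\cx\nu_{a_{0-},h_{0}}$.
\end{prop}

\begin{rmk}
For $a\equiv 0$ the potential is bounded by $H$, and one recovers the exponential moment bound of Khas'minskii's lemma \cite{Khasminskii59}. The left limit in \eqref{Eq band} is essential. It prevents the potential from jumping below the band and taking the band with it.
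\end{rmk}

\begin{proof}[Proof of Proposition \ref{Prop band}]
Both laws have mean $h_{0}$. So it is enough to show that
\begin{displaymath}
\E[\psi(C_{\infty})]\leq B(0,a_{0-},h_{0})
\end{displaymath}
for every test function $\psi$. Set
\begin{displaymath}
g_{t}:=g(C_{t},a_{t}),
\qquad
k_{t}:=v(C_{t},a_{t})-a_{t}g_{t},
\qquad
B_{t}:=B(C_{t},a_{t},h_{t})=k_{t}+g_{t}h_{t}.
\end{displaymath}
The processes $(g_{t})$ and $(k_{t})$ are c\`adl\`ag, adapted and of finite variation, and $(g_{t})$ is bounded. The process $M_{t}:=C_{t}+h_{t}=\E[C_{\infty}\mid\F_{t}]$ is a martingale. Integration by parts with one factor of finite variation \cite[Proposition~I.4.49]{JS03} gives
\begin{displaymath}
B_{t}-B_{0}=\int_{(0,t]}g_{s-}\,dh_{s}+\int_{(0,t]}(dk_{s}+h_{s}\,dg_{s}).
\end{displaymath}
In the first integral we write $dh_{s}=dM_{s}-dC_{s}$, and note that $g_{s-}=g_{s}$ for $dC$-almost every $s$. In the second we use the chain rule for functions of finite variation. With $a^{\mathrm{c}}$ denoting the continuous part of $a$, we obtain
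\begin{eqnarray*}
B_{t}-B_{0}-\int_{(0,t]}g_{s-}\,dM_{s}
&=&
\int_{0}^{t}\big(\partial_{c}B(C_{s},a_{s},h_{s})-g_{s}\big)\,dC_{s}
+\int_{0}^{t}\partial_{a}B(C_{s},a_{s},h_{s})\,da^{\mathrm{c}}_{s}
\\&&
+\sum_{0<s\leq t}\big(B(C_{s},a_{s},h_{s})-B(C_{s},a_{s-},h_{s})\big).
\end{eqnarray*}
The first term on the right is non-positive by Lemma \ref{Lem B} (3), since $h_{s}\leq a_{s}+H$. The other two are non-positive by Lemma \ref{Lem B} (2), since $a$ is non-increasing and $a_{s}\leq a_{s-}\leq h_{s}$. Therefore
\begin{displaymath}
0\leq B_{t}\leq B_{0}+\int_{(0,t]}g_{s-}\,dM_{s}.
\end{displaymath}
Further, $B_{0}\leq B(0,a_{0-},h_{0})$, again by Lemma \ref{Lem B} (2). The right-hand side of the last display is a non-negative local martingale, hence a supermartingale. So $\E[B_{t}]\leq B(0,a_{0-},h_{0})$.

As $t\to+\infty$, $M_{t}\to C_{\infty}$ a.s. Thus $h_{t}\to 0$, and $a_{t}\to 0$ because $0\leq a_{t}\leq h_{t}$. It follows that $B_{t}\to\psi(C_{\infty})$ a.s., and we conclude by Fatou's lemma.
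\end{proof}

\subsection{From the convex order to tail bounds}

The second point of the next lemma is an instance of a known principle for log-concave tails \cite{Pinelis98,Bentkus04}. We include the short argument.

\begin{lemma}
\label{Lem tails}
Let $\xi$ be a non-negative random variable.
\begin{enumerate}
\item If $\xi\cx Z_{m}$, then for every $t\geq 0$,
\begin{displaymath}
\PP(\xi\geq t)\leq e^{-(\sqrt{t}-\sqrt{m})_{+}^{2}/H},
\qquad
\PP(\xi\leq t)\leq e^{-(\sqrt{m}-\sqrt{t})_{+}^{2}/H}.
\end{displaymath}
\item If $\xi\cx Y_{a}$, then for every $t>0$,
\begin{displaymath}
\PP(\xi\geq t)\leq e\,\PP(Y_{a}\geq t),
\qquad
\PP(\xi\leq t)\leq e\,\PP(Y_{a}\leq t).
\end{displaymath}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $m=0$ then $\xi=0$ a.s. So let $m>0$ and $t>0$, and take $\theta=(1-\sqrt{m/t})/H$. By \eqref{Eq Laplace},
\begin{displaymath}
\E\big[e^{\theta(\xi-t)}\big]\leq e^{\theta(\sqrt{mt}-t)}
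=e^{-(\sqrt{t}-\sqrt{m})^{2}/H}.
\end{displaymath}
Since $\theta$ has the sign of $t-m$, Markov's inequality gives both bounds. The case $t=0$ follows by letting $t\downarrow 0$.

(2) The density of $Y_{a}$ on $(0,+\infty)$ is $H^{-1}e^{-(y+a)/H}I_{0}(2\sqrt{ay}/H)$. It is log-concave, because $I_{0}(z)=\prod_{k\geq 1}(1+z^{2}/j_{k}^{2})$, where the $j_{k}$ are the positive zeros of the Bessel function $J_{0}$. Hence $S(y):=\PP(Y_{a}\geq y)$ is log-concave on $\R$. With $\kappa:=-S'(t)/S(t)>0$, we have $S(y)\leq S(t)e^{-\kappa(y-t)}$ for all $y$. For $s=t-1/\kappa$,
\begin{displaymath}
\PP(\xi\geq t)\leq\kappa\,\E[(\xi-s)_{+}]
\leq\kappa\int_{s}^{+\infty}S(y)\,dy\leq e\,S(t).
\end{displaymath}
The same argument, applied to $-\xi$ and $-Y_{a}$, gives the lower tail.
\end{proof}

\section{Concentration for general Markov chains}
\label{Sec chains}

\subsection{Increasing events of the occupation field}

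We return to the chain $X$ of Section \ref{Sec Gauss}, with no symmetry assumption. Let $\U\subseteq[0,+\infty)^{V}$ be a non-empty increasing Borel set, and let
\begin{displaymath}
\tau:=\inf\{t\geq 0:\ell_{t}\in\U\}.
\end{displaymath}
We will measure $\tau$ with an arbitrary additive clock. Let $w:V\to[0,+\infty)$ be a function which is not identically zero, and set
\begin{displaymath}
A_{t}:=\int_{0}^{t}w(X_{s})\,ds,
\qquad
H:=\max_{x,y\in V}\E_{x}[A_{T_{y}}]>0 .
\end{displaymath}
The laws of Section \ref{Sec Bessel} are taken with this value of $H$. Finally, let
\begin{displaymath}
m_{x}:=\E_{x}[A_{\tau}],
\qquad
m_{\ast}:=\max_{x\in V}m_{x}.
\end{displaymath}
These are finite. Indeed, $\U$ contains $[r,+\infty)^{V}$ for some $r$, and the time needed to spend a duration $r$ in a given state has finite mean.

\begin{thm}
\label{Thm main}
For every $x\in V$, under $\PP_{x}$,
\begin{displaymath}
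A_{\tau}\cx\nu_{(m_{\ast}-H)_{+},\,m_{x}}\cx Z_{m_{x}} .
\end{displaymath}
In particular, if $m_{x}=m_{\ast}\geq H$, then $A_{\tau}\cx Y_{m_{\ast}-H}$.
\end{thm}

The plan is to apply Proposition \ref{Prop band} to $C_{t}=A_{t\wedge\tau}$. Given the current occupation field, the expected remaining cost depends on the current position by at most $H$, and this defines the band. The band moves downward because the occupation field grows. The potential can jump only when the chain does, and a.s. the band does not move as such a time is approached.

For $l\in[0,+\infty)^{V}$, let
\begin{displaymath}
\tau(l):=\inf\{t\geq 0: l+\ell_{t}\in\U\},
\qquad
h(x,l):=\E_{x}[A_{\tau(l)}].
\end{displaymath}
The times $t$ with $l+\ell_{t}\in\U$ form a half-line. So $\tau(l)<t$ if and only if $l+\ell_{r}\in\U$ for some rational $r\in[0,t)$. Thus $\tau(l)$ is a stopping time of the usual augmented filtration, and it is jointly measurable in $l$ and in the path. We denote by $\mathbf{e}_{x}$ the indicator vector of $x$, and by $(\vartheta_{t})_{t\geq 0}$ the time shifts.

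\begin{lemma}
\label{Lem h}
Let $x,y\in V$ and $l\in[0,+\infty)^{V}$.
\begin{enumerate}
\item The function $h(x,\cdot)$ is non-increasing, and $0\leq h(x,l)\leq m_{\ast}$.
\item One has $h(x,l)\leq H+h(y,l)$.
\item The function $s\mapsto h(x,l+s\mathbf{e}_{x})$ is continuous on $[0,+\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\U$ is increasing, $\tau(l)$ is non-increasing in $l$.

(2) Since $\ell_{T_{y}+t}\geq\ell_{t}\circ\vartheta_{T_{y}}$, we have $\tau(l)\leq T_{y}+\tau(l)\circ\vartheta_{T_{y}}$. Therefore
\begin{displaymath}
A_{\tau(l)}\leq A_{T_{y}}+A_{\tau(l)}\circ\vartheta_{T_{y}},
\end{displaymath}
and the claim follows from the strong Markov property.

(3) Let $s_{\ast}:=\inf\{s\geq 0: l+s\mathbf{e}_{x}\in\U\}\in[0,+\infty]$. The chain started from $x$ stays there for a positive time, so $h(x,l+s\mathbf{e}_{x})=0$ for $s\geq s_{\ast}$. For $s<s_{\ast}$, conditioning on the first jump gives
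\begin{displaymath}
h(x,l+s\mathbf{e}_{x})=\int_{s}^{s_{\ast}}e^{-q(x)(r-s)}
\Big(w(x)+\sum_{z\neq x}q(x,z)\,h(z,l+r\mathbf{e}_{x})\Big)\,dr .
\end{displaymath}
The expression in parentheses is bounded. So the right-hand side is continuous in $s$, and tends to $0$ as $s\uparrow s_{\ast}$ when $s_{\ast}$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm main}]
Let $C_{t}:=A_{t\wedge\tau}$, so that $C_{\infty}=A_{\tau}$. We have
\begin{displaymath}
(\tau-t)_{+}=\inf\{s\geq 0:\ell_{t}+\ell_{s}\circ\vartheta_{t}\in\U\}.
\end{displaymath}
By the Markov property, $h_{t}:=h(X_{t},\ell_{t})$ is a version of $\E_{x}[C_{\infty}-C_{t}\mid\F_{t}]$. By Lemma \ref{Lem h} (3), it is c\`adl\`ag, and continuous outside the jump times of $X$. Moreover, $h_{0}=m_{x}$.

Define
\begin{displaymath}
a(l):=\Big(\max_{y\in V}h(y,l)-H\Big)_{+}.
\end{displaymath}
By Lemma \ref{Lem h} (1) and (2), this function is non-increasing and
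\begin{equation}
\label{Eq static band}
a(l)\leq h(y,l)\leq a(l)+H
\qquad\text{for all } y \text{ and } l .
\end{equation}
Set $a_{t}:=\lim_{s\downarrow t}a(\ell_{s})$ and $a_{0-}:=a(0)=(m_{\ast}-H)_{+}$. The process $(a_{t})$ is c\`adl\`ag, adapted, non-increasing and non-negative, and $a_{0}\leq a_{0-}$. For $t>0$, we have $a_{t-}=\lim_{s\uparrow t}a(\ell_{s})$.

We check \eqref{Eq band}. The bound $h_{t}\leq a_{t}+H$ follows from \eqref{Eq static band} by taking limits from the right. For the bound $a_{t-}\leq h_{t}$ there are three cases.
\begin{itemize}
\item If $t=0$, it is contained in \eqref{Eq static band}.
\item If $t>0$ is not a jump time of $X$, then $h_{t}=h_{t-}$, and we take limits from the left in \eqref{Eq static band}.
\item Let $t$ be the $k$-th jump time of $X$. Condition on the path up to the previous jump, or up to time $0$ if $k=1$. Let $y$ and $l$ be the position and the occupation field at that moment. The monotone function $s\mapsto a(l+s\mathbf{e}_{y})$ has countably many discontinuities, and the holding time at $y$ is exponential. So a.s. $a_{t-}=a(\ell_{t})$. By \eqref{Eq static band}, applied at the new position $X_{t}$, this is at most $h_{t}$.
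\end{itemize}
Proposition \ref{Prop band} now gives the first comparison. The second is \eqref{Eq monotone a} with $a'=h=m_{x}$. The last assertion holds because $\nu_{a,a+H}$ is the law of $Y_{a}$.
\end{proof}

\subsection{Cover times}

Next is the result announced in \eqref{Eq intro} and \eqref{Eq intro cx}.

\begin{thm}
\label{Thm cover}
Consider an irreducible Markov chain on a finite set with at least two states, in discrete or in continuous time. Take $H=\thit$ and $a=\tcov-\thit$. Let $x$ be a state and $m=\E_{x}[\taucov]$.
\begin{enumerate}
\item Under $\PP_{x}$, one has $\taucov\cx\nu_{a,m}\cx Z_{m}$.
\item For every $\lambda\geq 0$,
\begin{displaymath}
\PP_{x}\big(\sqrt{\taucov}\geq\sqrt{m}+\sqrt{\lambda\thit}\big)\leq e^{-\lambda},
\qquad
\PP_{x}\big(\sqrt{\taucov}\leq\sqrt{m}-\sqrt{\lambda\thit}\big)\leq e^{-\lambda}.
\end{displaymath}
\item One has $\Var_{x}(\taucov)\leq\thit(2\tcov-\thit)$.
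\item If $m=\tcov$, then $\taucov\cx Y_{a}$ under $\PP_{x}$, and for every $t>0$,
\begin{displaymath}
\PP_{x}(\taucov\geq t)\leq e\,\PP(Y_{a}\geq t),
\qquad
\PP_{x}(\taucov\leq t)\leq e\,\PP(Y_{a}\leq t).
\end{displaymath}
\end{enumerate}
\end{thm}

\begin{proof}
In continuous time, (1) is Theorem \ref{Thm main} with $w\equiv 1$ and $\U=(0,+\infty)^{V}$. Indeed, the holding times are positive, so $\tau=\taucov$ a.s.

Given a discrete-time chain, perform its steps at the times of an independent Poisson process of rate $1$. This changes neither the expected hitting times nor the expected cover times. The discrete cover time is the conditional expectation of the continuous one given the sequence of steps. By Jensen's inequality it is smaller in the convex order. So (1) holds in discrete time too.

Points (2) and (4) follow from (1) and Lemma \ref{Lem tails}. Point (3) follows from (1) and \eqref{Eq var nu}.
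\end{proof}

\begin{rmk}
In continuous time, Theorem \ref{Thm main} gives the bounds (2), with the same constant $\thit$, for every increasing set $\U$. Examples are the time to visit a given number of states, the time to spend prescribed durations in all the states, and the time at which $\max_{x}\ell_{t}^{x}$ reaches a given level.
\end{rmk}

\subsection{The occupation field at inverse local times}

We now take for clock the time spent at a root $o$. Recall $\sigma(t)$ and $R$ from \eqref{Eq root}.

\begin{cor}
\label{Cor threshold}
Let $\U\subseteq[0,+\infty)^{V}$ be an increasing Borel set and let $p(t):=\PP_{o}(\ell_{\sigma(t)}\in\U)$. Then the inequality \eqref{Eq threshold} holds for all $0\leq s<t$.
\end{cor}

\begin{proof}
We may assume that $\U$ is non-empty. Take $w=\mathbf{e}_{o}$. By the strong Markov property at $T_{o}$, we have $\E_{x}[\ell^{o}_{T_{y}}]\leq\E_{o}[\ell^{o}_{T_{y}}]$, so $H=R$. Let $\Lambda:=\ell^{o}_{\tau}$ and $m:=\E_{o}[\Lambda]$. If $\ell_{\sigma(s)}\in\U$, then $\Lambda\leq s$. If $\ell_{\sigma(t)}\notin\U$, then $\Lambda\geq t$. By Theorem \ref{Thm main} and Lemma \ref{Lem tails} (1),
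\begin{displaymath}
\sqrt{m}-\sqrt{s}\leq\sqrt{R\log\frac{1}{p(s)}},
\qquad
\sqrt{t}-\sqrt{m}\leq\sqrt{R\log\frac{1}{1-p(t)}} .
\end{displaymath}
It remains to add the two inequalities.
\end{proof}

\begin{rmk}
Corollary \ref{Cor threshold} also applies to random interlacements \cite{Sznitman12}. Consider a connected transient network with Green's function $G$, and a finite set $S$ with equilibrium measure $e_{S}$. On $S$, the occupation field at level $u$ is that of a Poisson cloud of walks started with intensity $ue_{S}$. This is the restriction to $S$ of $\ell_{\sigma(u)}$ for the following chain on $S\cup\{o\}$. It follows the trace of the walk on $S$, goes to $o$ when the walk leaves $S$ forever, and jumps from $o$ to $x$ at rate $e_{S}(x)$. Since $\sum_{x}e_{S}(x)G(x,y)=1$ for $y\in S$, its excursions from $o$ hit $y$ at rate $1/G(y,y)$. So every increasing event of the occupation field on $S$ satisfies \eqref{Eq threshold} as a function of the level, with $R=\max_{y\in S}G(y,y)$.
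\end{rmk}

\section{Optimality and further questions}
\label{Sec sharp}

\subsection{Extremal chains and graphs}

Equality in Theorem \ref{Thm main} is attained with two states. Let $V=\{o,y\}$, $q(o,y)=q(y,o)=1/H$, $w=\mathbf{e}_{o}$ and $\U=\{l: l^{y}>a\}$. While the chain spends a duration $a$ at $y$, it makes a Poisson number of visits to $o$, with mean $a/H$. So $A_{\tau}$ has the law of $Z_{a}$ under $\PP_{y}$ and that of $Y_{a}$ under $\PP_{o}$.

For cover times, we replace the state $y$ by a graph in which each vertex is easy to hit, but whose covering takes a nearly deterministic amount of local time.

\begin{prop}
\label{Prop sharp}
Let $a>0$, and take $H=1$ in the definition of $Z_{a}$ and $Y_{a}$. There is a sequence of finite connected simple graphs for which the discrete-time simple random walk has the following properties.
\begin{enumerate}
\item The ratio $\tcov/\thit$ converges to $1+a$.
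\item From a worst starting point, $\taucov/\thit$ converges in law to $Y_{a}$.
\item From a suitable starting point, $\taucov/\thit$ converges in law to $Z_{a}$, and its mean converges to $a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K$ be the complete graph on $N$ vertices. Let $D$ be the complete bipartite graph with sides $S$ and $S'$, where $\vert S'\vert=n$ and $\vert S\vert=d:=\lceil(\log n)/a\rceil$. Join a vertex $o\in K$ to a vertex $y\in S$ by one edge. We first let $N\to+\infty$, and then $n\to+\infty$.

\textit{Step 1: $n$ is fixed.} From $o$, the walk crosses to $y$ with probability $1/N$. From any other vertex of $K$, it reaches $o$ after a geometric time of mean $N-1$. So the duration of a sojourn in $K$, divided by $N^{2}$, converges in law to $\calE$ and its mean tends to $1$, whatever the starting point in $K$.

Collapse each sojourn in $K$ to a single step. The resulting walk has a law which does not depend on $N$, and it is independent of the sojourns. In particular, the expected time spent in $D$ before $D$ is covered is $O(1)$, and so is the expected duration of a sojourn in $D$. By the coupon collector estimate, the expected time to cover $K$ is $O(N\log N)$ from any vertex of the graph. This is negligible compared with $N^{2}$.

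Let $J$ be the number of crossings from $y$ to $o$ before $D$ is covered. For $z\in D$, let $J_{z}$ be the number of such crossings before $T_{z}$. The above shows that, from a starting point $x$,
\begin{equation}
\label{Eq step 1}
\dfrac{\taucov}{N^{2}}\longrightarrow\1_{x\in K}\,\calE+\sum_{i=1}^{J}\calE_{i}
\end{equation}
in law and with convergence of the means, where the exponential variables are independent of $J$. Similarly, $\E_{x}[T_{z}]/N^{2}$ tends to $\1_{x\in K}+\E_{x}[J_{z}]$ if $z\in D$, and to $0$ if $z\in K$.

\textit{Step 2: $n\to+\infty$.} Cut the collapsed walk into rounds, each beginning with a visit to $S'$. The vertices of $S'$ visited in successive rounds are independent and uniform. During a round, the walk moves to a uniform vertex of $S$. If this vertex is $y$, the walk makes a geometric number of crossings to $o$, of mean $1/n$, before returning to $S'$. So the numbers $\xi_{1},\xi_{2},\dots$ of crossings in successive rounds are i.i.d., are independent of the vertices visited in $S'$, and satisfy
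\begin{displaymath}
\E[\xi_{1}]=\dfrac{1}{nd},
\qquad
\PP(\xi_{1}\geq 1)=\dfrac{1}{(n+1)d},
\qquad
\PP(\xi_{1}\geq 2)=\dfrac{1}{(n+1)^{2}d}.
\end{displaymath}
The expected number of crossings before the first round is at most $1/n$.

Hitting a given $z\in D$ takes on average at most $\max(n,d)$ rounds. By Wald's identity,
\begin{displaymath}
\E_{x}[J_{z}]\leq\dfrac{1}{n}+\dfrac{\max(n,d)}{nd}\longrightarrow 0,
\end{displaymath}
uniformly in $x$ and $z$. Hence $\thit/N^{2}\to 1$ in the iterated limit.

The number of rounds needed to cover $S'$, divided by $n\log n$, tends to $1$ in $L^{1}$. The expected number of rounds needed to cover $S$ is $O(d\log d)=o(n)$. Since $(n\log n)/(nd)\to a$, the variable $J$ converges in law to a Poisson variable of mean $a$. Wald's identity and Fatou's lemma give $\E_{x}[J]\to a$. By \eqref{Eq step 1}, in the iterated limit, $\taucov/N^{2}$ converges to $Y_{a}$ if $x\in K$ and to $Z_{a}$ if $x\in D$, in law and with the means. In particular, the worst starting points are eventually in $K$. Taking $N=N(n)$ large enough gives the required sequence.
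\end{proof}

By Proposition \ref{Prop sharp} and Fatou's lemma, the variance bound of Theorem \ref{Thm cover} (3) is asymptotically attained for each value of $\tcov/\thit$. The value $1$ is reached by letting $a\downarrow 0$. The tail bounds of Theorem \ref{Thm cover} (4) are optimal up to the factor $e$. Finally, with $H=1$, $\sqrt{Z_{a}}-\sqrt{a}$ converges in law to $\mathcal{N}(0,1/2)$ as $a\to+\infty$. So in Theorem \ref{Thm cover} (2), neither bound $e^{-\lambda}$ can be replaced by $Ce^{-c\lambda}$ with universal constants $C$ and $c>1$.

\subsection{Further questions}

For the GFF, the inequality \eqref{Eq threshold} has an exact refinement, given by the Gaussian isoperimetric inequality. The convex order does not provide the corresponding statement for Markov chains.

\begin{quest}
In the setting of Corollary \ref{Cor threshold}, take $H=R$. Let $a\geq 0$ and $0<s<t$. Does $p(s)\geq\PP(Y_{a}\leq s)$ imply $p(t)\geq\PP(Y_{a}\leq t)$?
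\end{quest}

Our results control the time at which a given level is reached. One may also ask about the level reached at a given time.

\begin{quest}
For a non-reversible chain and a fixed $t$, does $\max_{x}(\ell^{x}_{\sigma(t)})^{1/2}$ deviate from its median by more than $r$ with probability at most $Ce^{-r^{2}/R}$, for a universal constant $C$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{Aldous91}
{\sc Aldous, D.~J.}
\newblock Threshold limits for cover times.
\newblock {\em Journal of Theoretical Probability 4} (1991), 197--211.

\bibitem{Aldous16}
{\sc Aldous, D.~J.}
\newblock Weak concentration for first passage percolation times on graphs and general increasing set-valued processes.
\newblock {\em ALEA, Latin American Journal of Probability and Mathematical Statistics 13} (2016), 925--940.

\bibitem{Bentkus04}
{\sc Bentkus, V.}
\newblock On Hoeffding's inequalities.
\newblock {\em The Annals of Probability 32} (2004), 1650--1673.

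\bibitem{Burkholder84}
{\sc Burkholder, D.~L.}
\newblock Boundary value problems and sharp inequalities for martingale transforms.
\newblock {\em The Annals of Probability 12} (1984), 647--702.

\bibitem{Ding14}
{\sc Ding, J.}
\newblock Asymptotics of cover times via Gaussian free fields: bounded-degree graphs and general trees.
\newblock {\em The Annals of Probability 42} (2014), 464--496.

\bibitem{DLP12}
{\sc Ding, J., Lee, J.~R., and Peres, Y.}
\newblock Cover times, blanket times, and majorizing measures.
\newblock {\em Annals of Mathematics 175} (2012), 1409--1471.

\bibitem{EKMRS00}
{\sc Eisenbaum, N., Kaspi, H., Marcus, M.~B., Rosen, J., and Shi, Z.}
\newblock A Ray--Knight theorem for symmetric Markov processes.
\newblock {\em The Annals of Probability 28} (2000), 1781--1796.

\bibitem{JS03}
{\sc Jacod, J., and Shiryaev, A.~N.}
\newblock {\em Limit theorems for stochastic processes}, 2nd~ed.
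\newblock Springer, 2003.

\bibitem{Khasminskii59}
{\sc Khas'minskii, R.~Z.}
\newblock On positive solutions of the equation $\mathfrak{A}u+Vu=0$.
\newblock {\em Theory of Probability and its Applications 4} (1959), 309--318.

\bibitem{Marton96}
{\sc Marton, K.}
\newblock Bounding $\bar{d}$-distance by informational divergence: a method to prove measure concentration.
\newblock {\em The Annals of Probability 24} (1996), 857--866.

\bibitem{Pinelis98}
{\sc Pinelis, I.}
\newblock Optimal tail comparison based on comparison of moments.
\newblock In {\em High dimensional probability} (1998), vol.~43 of {\em Progress in Probability}, Birkh\"auser, pp.~297--314.

\bibitem{RevuzYor99}
{\sc Revuz, D., and Yor, M.}
\newblock {\em Continuous martingales and Brownian motion}, 3rd~ed.
\newblock Springer, 1999.

\bibitem{SS07}
{\sc Shaked, M., and Shanthikumar, J.~G.}
\newblock {\em Stochastic orders}.
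\newblock Springer, 2007.

\bibitem{Sznitman12}
{\sc Sznitman, A.-S.}
\newblock {\em Topics in occupation times and Gaussian free fields}.
\newblock European Mathematical Society, 2012.

\bibitem{Talagrand96}
{\sc Talagrand, M.}
\newblock Transportation cost for Gaussian and other product measures.
\newblock {\em Geometric and Functional Analysis 6} (1996), 587--600.

\bibitem{Zhai18}
{\sc Zhai, A.}
\newblock Exponential concentration of cover times.
\newblock {\em Electronic Journal of Probability 23} (2018), paper no.~32.

\end{thebibliography}

\end{document}
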